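# Surface tension and limit shapes of the elliptic SOS model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the surface tension of Baxter's elliptic solid-on-solid model with positive weights, at every slope and for every crossing parameter $0<\eta<1$. It is independent of the dynamical parameter, strictly convex, and conical at zero slope. We deduce the existence of limit shapes for general boundary conditions. For domain-wall boundary conditions with inhomogeneous spectral parameters, the limit shape is the saddle value of an explicit function on an annulus. On the homogeneous lattice it has a flat central facet bounded by an algebraic curve. The results apply to three-colourings of the square lattice with unequal fugacities.

## 1. Introduction

The purpose of this paper is to determine the macroscopic shape of the random surface described by the elliptic solid-on-solid (SOS) model. Baxter introduced the model in order to diagonalize the eight-vertex transfer matrix [1]. It contains his three-colouring problem [2], and it degenerates to the six-vertex model. Its thermodynamics has been studied at zero slope, in the cyclic case by Pearce and Seaton [3].

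For domain-wall boundary conditions (DWBC), the six-vertex partition function is Izergin's determinant [4]. Pakuliak, Rubtsov and Silantyev [5] found its elliptic counterpart as a sum over permutations, and Rosengren [6] found it as a sum of determinants, which he applied to three-colourings [7]. These formulae do not show what a typical surface looks like. Since the boundary forces the surface to tilt, one needs the free energy at every slope, that is, the surface tension.

For the six-vertex model, the Bethe Ansatz description of this function goes back to Sutherland, Yang and Yang [8]. It assumes that the roots condense on an unknown complex contour. The resulting variational problem was studied in [9, 10]. Kenyon and Prause [11] showed that solutions of such problems are envelopes of planes whose coefficients satisfy a conductivity equation. Recently Bufetov and Obukhov [12] justified the contour description for square ice, in the range they needed, and obtained the limit shape of alternating sign matrices. Bufetov [13] has announced the homogeneous domain-wall limit shape for $\Delta<-1$ and $-1<\Delta\le 1/2$, including an algebraic inner curve for $\Delta<-1$.

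For the elliptic model we know of no earlier formula for the surface tension or the limit shape. Its weights depend on the height itself, quasi-periodically when $\eta$ is irrational, so that a tilted surface cannot in general be wrapped around a cylinder. Moreover, the strict convexity theorem of [14], on which [12] relies, concerns gradient models with a monotonicity property and does not apply.

We attach to the model an annulus with a conductivity $\kappa$, obtained from a linear integral equation with an elliptic kernel. Let $m$ be the $\kappa$-harmonic function equal to $\pm1$ on the two halves of the outer circle and to $0$ on the inner one, and let $\nu$ be its conjugate. We prove that the surface tension at spectral parameter $u$ satisfies
$$\nabla\sigma_u\big(m(z),m(z-u)\big)=\big(\nu(z-u),-\nu(z)\big)$$
(Theorem 1). This gives a unique limit shape for every flexible boundary condition (Theorem 2). We then find the limit shape of the inhomogeneous domain-wall model of [5] (Theorem 3).

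The main new step avoids complex contours. We analyse only real Bethe roots and their small perturbations, which give the surface tension along one curve of slopes. We then introduce a third family of lines, in the spirit of Baxter's $Z$-invariance [15]. As its spectral parameter varies, commutativity of the transfer matrices carries this curve over the whole square of slopes. The envelope construction is that of [11]. The formula for the conductivity and the verification of minimality by a conjugate function have their square-ice prototypes in [12]. The count of critical points is modelled on the theory of dimers; see for example [16].

We do not treat fluctuations. It would be particularly interesting to describe the microscopic height of the facet for irrational $\eta$.

Section 2 describes the model and its variational principle. Section 3 constructs $\kappa$, $m$ and $\nu$. The surface tension is computed in Section 4 and the domain-wall limit shape in Section 5. Section 6 treats three-colourings and the trigonometric limit. An appendix collects the facts we need about critical points of $\kappa$-harmonic functions.

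## 2. The SOS model and its variational principle

### 2.1. Boltzmann weights

Fix $T>0$, put $\tau=iT$ and $q=e^{-\pi T}$, and let
$$\theta(u)=\frac{\sin\pi u}{\pi}\prod_{n\ge1}\frac{1-2q^{2n}\cos2\pi u+q^{4n}}{(1-q^{2n})^2},\qquad \vartheta(u)=\prod_{n\ge1}\big(1-2q^{2n-1}\cos2\pi u+q^{4n-2}\big).$$
The function $\vartheta(u)$ is a constant multiple of $e^{\pi iu}\theta(u+\tau/2)$ and is positive on $\mathbb R$. Fix $0<\eta<1$ and $\lambda\in\mathbb R$, and write $\vartheta_d=\vartheta(\lambda+\eta d)$.

A *height function* is an integer function on a part of $\mathbb Z^2$ that changes by $\pm1$ along each edge. Consider a plaquette with heights $a,b,b',c$ at the vertices $x$, $x+e_1$, $x+e_2$, $x+e_1+e_2$. For $0<u<\eta$ its weight is
$$W_u(a,b,b',c)=\begin{cases}\theta(\eta-u),&a\ne c,\\[2pt] \theta(u)\sqrt{\vartheta_b\vartheta_{b'}}/\vartheta_a,&a=c,\ b\ne b',\\[2pt] \theta(\eta)\,\vartheta\big(\lambda+\eta a+(b-a)u\big)/\vartheta_a,&a=c,\ b=b'.\end{cases}\tag{1}$$
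The weight of a height function is the product over its plaquettes. The weights (1) are positive and satisfy the Yang–Baxter equation [1, 3].

The weights of [5], taken at $\hbar=\eta$, $u_i-v_j=-u$ and dynamical parameter $\lambda+\tau/2+\eta a$, are those of (1) multiplied by
$$(\vartheta_{b'}/\vartheta_b)^{1/2}\,e^{\pi i(1-\eta)(b'-b)/2}\,e^{\pi iu(a+c-b-b')/2}.\tag{2}$$
The product of these factors depends only on the boundary heights, so both sets of weights define the same measure. Directly from (1),
$$W_u(a,b,b',c)=W_u(a,b',b,c)=\Big(\frac{\vartheta_b\vartheta_{b'}}{\vartheta_a\vartheta_c}\Big)^{1/2}W_{\eta-u}(b,a,c,b').\tag{3}$$

### 2.2. Surface tension

Let $\mathcal N=[-1,1]^2$. For $p\in\mathcal N$, let $Z_n(p,\delta;\lambda)$ be the total weight of the height functions on $[0,n]^2$ with $|h(x)-p\cdot x|\le\delta n$. The *surface tension* is
$$\sigma_u(p)=-\lim_{\delta\to0}\limsup_{n\to\infty}n^{-2}\log Z_n(p,\delta;\lambda).\tag{4}$$

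Let $O$ be the closure of $\lambda+\eta\mathbb Z$ in $\mathbb R/\mathbb Z$. Any point of $O$ can be brought close to any other by a shift of the heights that is bounded in terms of the required accuracy. Hence
$$Z_n(p,\delta;\lambda')\le e^{\varepsilon n^2}Z_n(p,2\delta;\lambda'')\qquad\text{for }\lambda',\lambda''\in O,\ n\ge n_0(\varepsilon,\delta).\tag{5}$$

A *profile* is a Lipschitz function $\varphi$ on $\mathbb R^2$ with $\nabla\varphi\in\mathcal N$. Its *rounding* $2\lfloor(\varphi(x)-x_1-x_2)/2\rfloor+x_1+x_2$ is a height function.

Let $\Omega$ be a bounded domain with piecewise smooth boundary, and consider the plaquettes that meet $n\Omega$. Their spectral parameters may vary within a compact subset of $(0,\eta)$. We assume that after rescaling they converge in $L^1(\Omega)$ to a function $u(P)$, and we set
$$\mathcal E(\varphi)=\int_\Omega\sigma_{u(P)}(\nabla\varphi(P))\,dP .$$

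A *boundary condition* requires $h=h_n^0$ outside $n\Omega$, where $h_n^0$ are height functions on $\mathbb Z^2$ and $h_n^0(n\,\cdot)/n$ converges to a profile $\varphi_0$. Let $\mathcal A$ be the compact convex set of profiles equal to $\varphi_0$ outside $\Omega$, and let $\varphi_-$ and $\varphi_+$ be its least and greatest elements. The boundary condition is *flexible* if $\varphi_-<\varphi_+$ in $\Omega$.

The next proposition adapts the argument of Cohn, Kenyon and Propp [17]. Related height-dependent models are treated in [18].

**Proposition 1.** *(i) The function $\sigma_u$ is convex and continuous on $\mathcal N$, and*
$$\sigma_u(1,1)=-\log\theta(\eta-u),\qquad\sigma_u(s,t)=\sigma_u(t,s)=\sigma_{\eta-u}(s,-t).\tag{6}$$

*(ii) Let $Z_n(\varphi,\delta)$ be the total weight of the height functions on $n\Omega$ that lie within $\delta n$ of $n\varphi(\cdot/n)$. The upper and lower limits of $n^{-2}\log Z_n(\varphi,\delta)$, taken uniformly over dynamical parameters in $O$, tend to $-\mathcal E(\varphi)$ as $\delta\to0$.*

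*(iii) For $\varphi\in\mathcal A$, the same holds when a flexible boundary condition is imposed.*

*Proof.* The logarithms of the weights are bounded and Lipschitz in $u$, and a height has two possible values once a neighbour is known. So discarding $\varepsilon n^2$ plaquettes, or changing $u(P)$ by $\varepsilon$ in $L^1$, costs a factor $e^{O(\varepsilon n^2)}$. We may therefore assume that $u(P)$ is constant on each of finitely many rectangles. Also, $\sigma_u$ is bounded, and it is lower semicontinuous by (4).

Fix $\varepsilon>0$ and cut the plane into squares $Q$ of side $\rho$. By Rademacher's theorem and averaging over translations of the grid, we can choose $\delta'\le\varepsilon/20$, then $\rho$, then the grid, so that outside a set of area $\varepsilon$:

- on each $Q$, the profile $\varphi$ is within $\delta'\rho/4$ of an affine function of slope $p_Q$;
- $\limsup n^{-2}\log Z_n(p_Q,2\delta';\lambda)\le-\sigma_u(p_Q)+\varepsilon$.

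We may also require either of the inequalities $\pm\big(\sum_Q\rho^2\sigma_u(p_Q)-\mathcal E(\varphi)\big)\le O(\varepsilon)$. For $\delta<\delta'\rho/4$, restricting $h$ to the squares and using (5) gives the upper bound in (ii).

For the lower bound, take a profile $g$ and a grid of large side $\ell$. On each square choose a height function within $3\delta'\ell$ of $g$. Move the squares apart to leave corridors of width $\varepsilon\ell$, shifting a square by one more lattice step if parity requires it. Distances between different squares grow by at least $\varepsilon\ell-O(1)$, so the resulting function is $1$-Lipschitz for the $\ell^1$ distance. It extends to a height function by $h(x)=\min_y\big(h(y)+|x-y|_1\big)$.

Apply this first to an affine $g$, with a fixed $\ell$ that nearly attains the upper limit in (4), and let $n\to\infty$. By (5) we obtain height functions within $O(\varepsilon n)$ of $g$, of total weight at least $e^{-n^2(\sigma_u(p)+O(\varepsilon))}$. Thus the upper limit in (4) may be replaced by the lower limit. Now apply the construction to $g=n\varphi(\cdot/n)$ and $\ell=\rho n$, using the rounding of $g$ on the exceptional squares. This proves (ii).

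By (ii), $\mathcal E$ is lower semicontinuous under uniform convergence. Applied to profiles that alternate between two slopes on thin strips, this gives convexity of $\sigma_u$. A finite, lower semicontinuous, convex function on a polygon is continuous [19, Theorem 10.2]. For $p=(1,1)$, all but $O(\delta n^2)$ increments equal $+1$, which gives the first formula in (6). The other two follow from (3).

For (iii), put $\varphi_\varepsilon=(1-\varepsilon)\varphi+\varepsilon(\varphi_-+\varphi_+)/2$. By convexity, $\mathcal E(\varphi_\varepsilon)\le\mathcal E(\varphi)+O(\varepsilon)$. Replace each $h$ close to $\varphi_\varepsilon$ by the median of $h$ and the two extreme height functions satisfying the boundary condition. Since $\varphi_-<\varphi_\varepsilon<\varphi_+$ in $\Omega$, this changes $h$ only in a boundary layer whose relative area vanishes with $\delta$. ∎

## 3. The conductivity and the parametrization of slopes

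### 3.1. An integral equation

For $0<a<1$ put
$$k_a(y)=\frac1\pi\,\partial_a\log|\theta(a+iy)|=\sum_{n\in\mathbb Z}\frac{\sin2\pi a}{\cosh2\pi(y+nT)-\cos2\pi a}.$$
This function is even and $T$-periodic, and has the sign of $1-2a$. Its Fourier coefficients are
$$\hat k_a(\omega)=\int_{-T/2}^{T/2}k_a(y)e^{i\omega y}dy=\frac{\sinh(\frac12-a)\omega}{\sinh(\omega/2)},\qquad\omega\in\frac{2\pi}T\mathbb Z .$$

The kernel $K=k_\eta$ has $L^1$ norm $|1-2\eta|<1$ over a period. For $0\le B\le T/2$ the equation
$$g^B(y)+\int_{-B}^BK(y-y')\,g^B(y')\,dy'=g(y)\tag{7}$$
is therefore solved by its Neumann series. Let $\xi_B$ and $\rho_B$ be the solutions for $g=1$ and $g=k_{\eta/2}$, the dressed charge and the root density. Put
$$\langle g\rangle_B=\int_{-B}^B\xi_B\,g=\int_{-B}^Bg^B,\qquad\chi(B)=\xi_B(B),\qquad\kappa(B)=\frac{\pi}{4\chi(B)^2}.\tag{8}$$

**Lemma 1.** *The function $\chi$ is positive and analytic, $\chi(0)=1$, and $\xi_{T/2}\equiv1/(2-2\eta)$. For smooth even $f$ and $g$,*
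$$\frac d{dB}\int_{-B}^Bf\,g^B=2f^B(B)\,g^B(B),\qquad\frac d{dB}\,\frac{g^B(B)}{\chi}=\frac{\langle g''\rangle_B}{2\chi^2}.\tag{9}$$

*Proof.* Analyticity and the special values are immediate from (7). Let $r_\pm=K(\cdot\mp B)^B$. For any smooth $g$, differentiation of (7) gives
$$\partial_Bg^B=-g^B(B)r_+-g^B(-B)r_-,\qquad\partial_yg^B=(g')^B+g^B(B)r_+-g^B(-B)r_- .$$
Since $\int fr_\pm=f(B)-f^B(B)$ for even $f$, the first formula in (9) follows.

Adding the two identities at $y=B$ gives
$$\frac d{dB}\,g^B(B)=(g')^B(B)-2r_-(B)\,g^B(-B).$$
For $g=1$ this reads $\chi'=-2r_-(B)\chi$, so $\chi>0$. For even $g$ it gives $(g^B(B)/\chi)'=(g')^B(B)/\chi$. For the odd function $g'$ it gives
$$\big(\chi\,(g')^B(B)\big)'=\chi\,(g'')^B(B)=\tfrac12\tfrac d{dB}\langle g''\rangle_B .$$
Integrating from $B=0$ completes the proof. ∎

**Lemma 2.** *The density $\rho_B$ is positive on $[-B,B]$, and $r(B)=\int_{-B}^B\rho_B$ increases from $0$ to $1/2$ with positive derivative. For $0<x<\eta/2$,*
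$$\log\frac{\theta(\eta/2+x)}{\theta(\eta/2-x)}>\int_{-B}^B\rho_B(y)\log\Big|\frac{\theta(\eta+x+iy)}{\theta(\eta-x+iy)}\Big|\,dy.\tag{10}$$
*The same holds for $q=0$ and $0\le B<\infty$.*

*Proof.* Suppose $\eta\ge1/2$. Then $K\le0$, so the Neumann series of $\rho_B$ is positive. Since $|\theta(a+iy)|$ is a decreasing function of $\cos2\pi a$, the left side of (10) is positive and the right side is not.

Suppose $\eta<1/2$. As in [20], extend $\rho=\rho_B$ to the whole period by (7), and let $\rho_{\rm out}$ be its part outside $[-B,B]$. Then
$$2\cosh(x\omega)\,\hat\rho=\frac{\cosh x\omega}{\cosh(\eta\omega/2)}\Big(1+\frac{\sinh(\frac12-\eta)\omega}{\sinh\frac12(1-\eta)\omega}\,\hat\rho_{\rm out}\Big).\tag{11}$$
Both fractions are Fourier transforms of positive functions. At $x=0$, this says that $\rho=\rho_\infty+R*\rho_{\rm out}$ with $\rho_\infty>0$, $R>0$ and $\int R=(1-2\eta)/(2-2\eta)<1$. Hence $\rho>0$ everywhere.

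It follows that the function with coefficients (11) is positive for $0\le x<\eta/2$. Its value at the origin, multiplied by $\pi$, is the $x$-derivative of the difference of the two sides of (10). This proves (10).

In both cases $r'=2\chi\rho_B(B)>0$ by (9), and $r(T/2)=(1-\eta)/(2-2\eta)=1/2$. For $q=0$ one uses Fourier integrals in place of series. ∎

### 3.2. Harmonic functions on the annulus

Let
$$\mathbb A=\{z=x+iy:\ x\in\mathbb R/2\eta\mathbb Z,\ 0<y<T/2\}.$$
We call $y=0$ the *outer* circle and $y=T/2$ the *inner* circle. A function $F$ is *$\kappa$-harmonic* if $\operatorname{div}(\kappa(y)\nabla F)=0$.

The *extension* of a bounded function $f$ on the outer circle is the bounded $\kappa$-harmonic function equal to $f$ there and to the mean of $f$ on the inner circle. It can be written explicitly. Put $\omega_k=\pi k/\eta$ and $c_k(y)=\langle\cosh(\omega_k\,\cdot)\rangle_y$. By (9) we have $(\kappa c_k')'=\omega_k^2\kappa c_k$, with $c_k(0)=0$ and $c_k'(0)=2$. So the extension of $f=\sum f_ke^{i\omega_kx}$ is
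$$F(z)=f_0+\sum_{k\ne0}f_k\,e^{i\omega_kx}\;2c_k(y)\int_y^{T/2}\frac{\chi(v)^2}{c_k(v)^2}\,dv .\tag{12}$$

The flux of $F$ through horizontal circles vanishes. It therefore has a single-valued *conjugate* $G$, defined by
$$G_x=\kappa F_y,\qquad G_y=-\kappa F_x$$
and normalized to have mean zero on the inner circle.

Since $\xi_{T/2}$ is constant, $c_k(T/2)$ is elementary. If $f$ is a step function with jumps $J_l$ at the points $x_l$, then (12) gives
$$F_y\Big(x+\frac\tau2\Big)=-\frac1{2\eta(1-\eta)}\sum_lJ_l\,\zeta(x-x_l),\qquad\zeta(x)=\sum_{k\ge1}\frac{\sin(\pi kx/\eta)}{\sinh(\pi kT/2\eta)}.\tag{13}$$
Up to scale, $\zeta$ is Jacobi's zeta function for the lattice $2\eta\mathbb Z+\tau\mathbb Z$.

Let $m$ be the extension of $\epsilon(x)=\operatorname{sign}\sin(\pi x/\eta)$, and let $\nu$ be its conjugate. Both change sign under $z\mapsto z+\eta$. In the variable $x$, the function $m$ is odd and $\nu$ is even.

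**Proposition 2.** *For $0<x<\eta$ put $g_x(v)=\log|\theta(\eta-x+iv)/\theta(x+iv)|$. Then*
$$m(x+iB)=1-\langle k_x+k_{\eta-x}\rangle_B,\qquad\nu(x+iB)=\frac{g_x^B(B)}{2\chi(B)}.\tag{14}$$
*For $0<u<\eta$, the map $\Phi_u(z)=(m(z),m(z-u))$ is an analytic diffeomorphism of $\mathbb A$ onto $(-1,1)^2\setminus\{0\}$.*

*Proof.* The function $g_x(v)$ is harmonic in $(x,v)$, and $\partial_xg_x=-\pi(k_x+k_{\eta-x})$. By (9), the right sides of (14) are therefore a $\kappa$-harmonic function and a conjugate of it.

The first right side is bounded, equals $1$ at $B=0$, and vanishes at $B=T/2$. As $x\to0$, the kernel $k_x$ tends to a delta function, so this expression tends to $1-\xi_B(0)-\langle K\rangle_B$, which is zero by (7). The same holds as $x\to\eta$. These are the boundary values of $m$ on the rectangle $0<x<\eta$, which proves the first formula. Both sides of the second formula vanish at $x=\eta/2$, so it holds too.

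Let $F$ be a nontrivial linear combination of $m(z)$ and $m(z-u)$. It has at most four jumps, and $F(z+\eta)=-F(z)$. A critical point in $\mathbb A$ would give four zeros of its gradient on the doubled annulus, in addition to two on the inner circle. This contradicts Lemma A1, so $\Phi_u$ is a local diffeomorphism.

By the maximum principle, $|m|<1$ and $m$ has the sign of $\epsilon(x)$. Thus $\Phi_u$ takes values in the punctured square. It tends to $0$ at the inner circle and to $\partial\mathcal N$ at the outer one, so it is a covering. The image of a horizontal circle passes once through each quadrant, so the degree is one. ∎

## 4. Computation of the surface tension

In Sections 4.1 and 4.2, $\eta$ is rational. We fix a positive integer $L$ such that $L$ and $L\eta$ are multiples of $4$. The integers $N_1$, $N_2$, $N=N_1+N_2$ and $M$ are multiples of $L$.

### 4.1. Transfer matrices

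A *state* is a sequence $h(0),\dots,h(N)$ with steps $\pm1$ and $h(N)=h(0)+N-2M$, taken modulo adding $L$ to all heights. For states with $|h'(j)-h(j)|=1$ for all $j$, put
$$\mathbb T(u_1,u_2)_{hh'}=e^{NH(h'(0)-h(0))}\prod_{j=0}^{N-1}W_{u(j)}\big(h(j),h(j+1),h'(j),h'(j+1)\big).$$
Here $H\in\mathbb R$, and $u(j)=u_1$ for $j<N_1$, $u(j)=u_2$ otherwise. All other entries are zero.

For $u_1,u_2\in(0,\eta)$ this matrix is irreducible: the states $\min(h+i,\,h'+k-i)$, $0\le i\le k$, join $h$ to $h'$ for a suitable large $k$. The weights are invariant under a shift of the heights by $N-2M$. The Yang–Baxter equation therefore implies that the matrices with the same $H$ and the same $u_2-u_1$ commute.

We write $\Lambda$ for the spectral radius.

**Lemma 3.** *Let $N\to\infty$ with $N_i/N\to n_i$ and $1-2M/N\to S\in(-1,1)$. Let $V$ be the diagonal matrix $h(N_1)-h(0)$. For $u_1,u_2,u\in(0,\eta)$,*
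$$\frac1N\log\Lambda\big(e^{\varepsilon V}\mathbb T(u_1,u_2)\big)\to\max_{n_1s_1+n_2s_2=S}\big[Hs_0+\varepsilon n_1s_1-n_1\sigma_{u_1}(s_0,s_1)-n_2\sigma_{u_2}(s_0,s_2)\big],\tag{15}$$
*where the maximum is also over $s_0$. If $n_1,n_2>0$, then*
$$\frac1N\log\Lambda\big(\mathbb T(0,u)\big)\to n_1\log\theta(\eta)+\max_{n_1s+n_2t=S}\big[Hs-n_2\sigma_u(s,t)\big].\tag{16}$$

*Proof.* Take $k=\ell N$, and let $N\to\infty$ and then $\ell\to\infty$. For a nonnegative matrix, $\Lambda^k$ lies between any diagonal entry of the $k$-th power and the sum of all its entries.

In (15), the $k$-th power describes two rectangles $k\times N_1$ and $k\times N_2$ glued into a cylinder. Their mean slopes along the cylinder agree up to $O(1/\ell)$, and their mean transverse slopes satisfy the stated constraint. Proposition 1(ii), compactness and Jensen's inequality give the upper bound. For the lower bound, round a profile that is affine on each rectangle, has slopes in the interior of $\mathcal N$, and rises by a multiple of $L$ in $k$ steps. Then apply Proposition 1(iii) to each rectangle.

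For (16), note that $W_0(a,b,b',c)=\theta(\eta)\delta_{bb'}$. Place the state on the lattice path from $(0,0)$ through $(N_1,0)$ to $(N_1,N_2)$. Apart from the factor $\theta(\eta)^{N_1}$, the matrix $\mathbb T(0,u)$ translates this path by $e_1$ and adds a column of $N_2$ plaquettes. Its $k$-th power describes one rectangle $k\times N_2$ whose long sides are identified by
$$h\big(x+(N_1,N_2)\big)=h(x)+N-2M .$$
The mean slope then satisfies $n_1s+n_2t=S+O(1/\ell)$, and the same two bounds apply. ∎

### 4.2. Real Bethe roots

Consider the homogeneous matrix $\mathbb T(u,u)$. Put $x=\eta/2-u$, $\mathfrak p(y)=\int_0^yk_{\eta/2}$ and $\Theta(y)=\int_0^yK$. We use the algebraic Bethe Ansatz of Felder and Varchenko [21], in the form given for the cyclic model in [22, Section 2].

*If the numbers $y_1,\dots,y_M$, close to the real axis and distinct modulo $T$, satisfy*
$$N\mathfrak p(y_j)-\sum_{l}\Theta(y_j-y_l)=j-\frac{M+1}2-\frac{iNH}\pi,\tag{17}$$
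*then the Bethe vector $\Psi$, which does not depend on $u$, satisfies $\mathbb T(u,u)\Psi=\Lambda_{\rm B}\Psi$ with*
$$\Lambda_{\rm B}=e^{NH}\theta(\tfrac\eta2+x)^N\prod_l\frac{\theta(\eta-x-iy_l)}{\theta(x+iy_l)}+e^{-NH}\theta(\tfrac\eta2-x)^N\prod_l\frac{\theta(\eta+x+iy_l)}{\theta(x+iy_l)}.\tag{18}$$

In the notation of [22], we have taken $\eta v_l=-\eta/2-iy_l$ and $\omega=e^{NH}$, and moved the factor $\omega^{h(0)}$ from the vector into the matrix. The eigenvalue relation holds for every $\omega\ne0$; the root-of-unity condition in [22] serves only to make that factor periodic. By our divisibility assumptions, (2) amounts to a diagonal conjugation and all signs are trivial.

After removal of a scalar, $\Psi$ is analytic in $q$ near $q=0$. At $q=0$ it is independent of $h(0)$ and is the Bethe vector of the six-vertex model with weights $\theta(\eta-u),\theta(u),\theta(\eta)$. For that model, (17) and (18) hold for all real $\eta$.

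**Proposition 3.** *Let $\eta$ be rational, $u\ne\eta/2$, and $z=\eta/2+iB\in\mathbb A$. The function $\sigma_u(s,t)-\nu(z-u)\,s$ attains its minimum on $\mathcal N$ only at $\Phi_u(z)$.*

*Proof.* By (6) and the parities of $m$ and $\nu$, we may assume $u<\eta/2$. The continuation in Steps 1 and 2 follows the approach of [20, 23, 24] to the six-vertex model.

*Step 1: the roots.* For $Y$ in the complex Banach space $C^1[-\frac12,\frac12]$, consider the equation
$$\mathfrak p(Y(t))-r\int\Theta\big(Y(t)-Y(t')\big)\,d\mu(t')=rt-\frac{iH}\pi.\tag{19}$$
Let $\mu$ be Lebesgue measure, $H=0$ and $r=r(B)$. By Lemma 2, the inverse $Y_0$ of $y\mapsto r^{-1}\int_0^y\rho_B$ is a solution. The linearization at $Y_0$ is the operator (7) applied to $\rho_B\,\delta Y$, so it is invertible.

Now replace $\mu$ by the uniform measure on the points $t_j=(j-\frac{M+1}2)/M$. This changes the holomorphic map (19) by $O(1/M)$, uniformly near $Y_0$. Let $M/N\to r(B)$ and take $r=M/N$. For large $N$, the implicit function theorem gives a locally unique solution for $|H|<H_0$, with $H_0$ independent of $N$. The numbers $y_j=Y(t_j)$ are distinct and solve (17), and $Y$ converges to the solution for Lebesgue measure.

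The construction is analytic in $(\eta,q,H)$ and uniform on compact sets of parameters. We use it with $M/N$ fixed, along the path in the $(\eta,q)$-plane from $(\frac12,0)$ to $(\eta,0)$ and then to $(\eta,q)$.

*Step 2: the leading eigenvalue.* At $(\frac12,0)$ and $H=0$ we have $\Theta=0$. The Bethe vector is then proportional to $\prod_{j<l}\sin\big(\pi(d_l-d_j)/N\big)$, where $d_1<\dots<d_M$ are the positions of the down steps. It is positive, so $\Lambda_{\rm B}=\Lambda$.

Since the Perron–Frobenius eigenvalue is simple, this equality holds near the starting point. By analyticity it holds along the first segment, with $u/\eta$ fixed.

At $(\eta,0)$ the Bethe vector is nonzero. Indeed, by Korepin's formula [25], its pairing with the dual Bethe vector is a nonzero multiple of the Jacobian of (17). The Jacobi matrix is
$$N\big(\rho_B(y_j)+o(1)\big)\delta_{jl}+K(y_j-y_l).$$
It is invertible because
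$$\sum_l\frac{|K(y_j-y_l)|}{N\rho_B(y_l)}\le|1-2\eta|+o(1)<1 .$$
Thus $\Psi$ is the Perron–Frobenius vector at $(\eta,0)$, and it remains so for small $q$ and $H$. Analyticity now gives $\Lambda_{\rm B}=\Lambda$ on the second segment for $|H|<H_0$.

*Step 3: the limit.* By (10), the first term of (18) dominates exponentially for small $H$. Put $E(y)=\log\big(\theta(\eta-x-iy)/\theta(x+iy)\big)$. By (14), $s=1-2r(B)=m(z)$. Comparing with (15) for $n_2=0$, we obtain
$$f(s,H):=\max_t\big[Ht-\sigma_u(s,t)\big]=H+\log\theta(\eta-u)+r\operatorname{Re}\int E(Y(t))\,dt .$$

*Step 4: derivatives.* At $H=0$, equation (19) gives $\rho_B\,\partial_HY=-i\xi_B/\pi$. The even part of $E'$ is $-i\pi(k_x+k_{\eta-x})$. Hence
$$\partial_Hf(s,0)=1-\langle k_x+k_{\eta-x}\rangle_B=m(z-u).$$
So $t=m(z-u)$ is the unique minimizer of $\sigma_u(s,\cdot)$.

Next, $f(s,0)=\log\theta(\eta-u)+\int g_x\rho_B$. Differentiating this and $r(B)$ by (9) gives
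$$-\partial_sf(s,0)=\frac{g_x^B(B)}{2\chi(B)}=\nu(z-u).$$
This quantity is strictly monotone in $B$. Indeed, $m_x(z)=0$ by symmetry, so Proposition 2 forces $m_x(z-u)\ne0$, that is, $\nu_y(z-u)\ne0$. Hence the convex function $-f(\cdot,0)=\min_t\sigma_u(\cdot,t)$ has slope $\nu(z-u)$ only at $s=m(z)$. ∎

### 4.3. A third family of lines

We now return to arbitrary $\eta$.

**Theorem 1.** *Let $0<u<\eta<1$, $T>0$ and $\lambda\in\mathbb R$. The surface tension is independent of $\lambda$. It is determined by $\sigma_u(1,1)=-\log\theta(\eta-u)$ and*
$$\nabla\sigma_u\big(m(z),m(z-u)\big)=\big(\nu(z-u),-\nu(z)\big),\qquad z\in\mathbb A.\tag{20}$$
*It is strictly convex in $(-1,1)^2$ and analytic there away from the origin, with*
$$\det\operatorname{Hess}\sigma_u(\Phi_u(z))=\kappa(\operatorname{Im}z)^2 .$$
*The origin is a conical point. The subdifferential $\partial\sigma_u(0)$ is the convex hull of the curve $(\nu_*(x-u),-\nu_*(x))$, where*
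$$\nu_*(x)=2(1-\eta)\sum_{k\ge1,\ k\text{ odd}}\frac{\cos(\pi kx/\eta)}{k\sinh(\pi kT/2\eta)}.\tag{21}$$

*Proof. Rational $\eta$.* Choose $u_1\in(0,\eta-u)$ and $u_2=u_1+u$, both different from $\eta/2$. Let $z=\eta/2-u_1+iB$. Fix $n_1,n_2>0$ with sum $1$, and put
$$(s,t)=\Phi_u(z),\qquad S=n_1s+n_2t,\qquad H=n_1\nu(z)+n_2\nu(z-u).$$
Apply Proposition 3 to $u_1$ and to $u_2$. It shows that at $\varepsilon=0$ the maximum in (15) is attained only at
$$s_0=m(\eta/2+iB),\qquad s_1=s,\qquad s_2=t .$$

Let $\varpi$ be the probability distribution proportional to the product of the left and right Perron–Frobenius vectors of $\mathbb T(u_1,u_2)$. The left side of (15) is convex in $\varepsilon$, and its derivative at $0$ is $\mathbb E_\varpi V/N$. The limit is differentiable at $0$, so
$$\mathbb E_\varpi V/N_1\to s.\tag{22}$$

The matrix $\mathbb T(0,u)$ belongs to the same commuting family, so it has the same positive left and right eigenvectors. Thus $\varpi$ is also stationary for the Markov chain obtained by normalizing $\mathbb T(0,u)$ with the right eigenvector. Under this chain, $h'(j)=h(j+1)$ for $j<N_1$. The first $N_1$ increments therefore have equal means, and
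$$\frac1N\,\partial_H\log\Lambda\big(\mathbb T(0,u)\big)=\mathbb E_\varpi\big[h(1)-h(0)\big]=\mathbb E_\varpi V/N_1 .$$

By (22) and convexity in $H$, the number $s$ is a subgradient of the limit (16). Equivalently, $(s,t)$ attains the maximum in (16). If $\sigma_u$ is differentiable at $(s,t)$, it follows that
$$n_2\,\partial_s\sigma_u-n_1\,\partial_t\sigma_u=n_1\nu(z)+n_2\nu(z-u).$$
Two different choices of $n_1$ give (20). Thus (20) holds for almost every $z$ with $u-\eta/2<\operatorname{Re}z<\eta/2$.

By (6), $\sigma_u(s,t)=\sigma_{\eta-u}(t,-s)$. Hence (20) for the pair $(\eta-u,\,z-u)$ implies (20) for $(u,z)$. Repeated use of this fact covers almost all of $\mathbb A$. Since $\sigma_u$ is locally Lipschitz and the right side of (20) is continuous, the formula holds everywhere.

*Irrational $\eta$.* Now $O=\mathbb R/\mathbb Z$. Take rational $\eta_k\to\eta$, and denote the surface tensions by $\sigma^{(k)}$ and $\sigma$. The functions $m$ and $\nu$ depend continuously on $\eta$, so it suffices to show that $\sigma^{(k)}(p)\to\sigma(p)$ for rational $p\in(-1,1)^2$.

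By Proposition 1(iii), there is an even $n$ with $np\in2\mathbb Z^2$ such that the partition function of $[0,n]^2$, with the rounding of $p\cdot x$ on the boundary, exceeds $e^{-n^2(\sigma(p)+\varepsilon)}$ for all $\lambda$. By continuity, the same holds for $\eta_k$ when $k$ is large. Tiling the plane with such squares gives $\sigma^{(k)}(p)\le\sigma(p)+\varepsilon$.

For the reverse inequality, take $v\in\partial\sigma(p)$. Sum the weights of all height functions on $[0,n]^2$ with $h(0)=0$, each multiplied by $\exp\sum_xv\cdot(\nabla h(x)-p)$. By Proposition 1(ii) and compactness, for some $n$ this sum is less than $e^{-n^2(\sigma(p)-\varepsilon)}$ for all $\lambda$. Again the same holds for $\eta_k$. The supremum of this sum over $\lambda$ is submultiplicative when squares are joined, so $\sigma^{(k)}(p)\ge\sigma(p)-\varepsilon$.

*The remaining statements.* The Jacobian of $(\nu(z-u),-\nu(z))$ is $\kappa^2$ times that of $\Phi_u$. This gives the Hessian determinant, and with convexity it gives strict convexity. The set $\partial\sigma_u(0)$ is the convex hull of the limits of $\nabla\sigma_u$ at $0$ [19, Theorem 25.6]. These limits are the values of (20) on the inner circle, where (13) gives $\nu=\nu_*$. ∎

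**Theorem 2.** *For every flexible boundary condition, $\mathcal E$ has a unique minimizer $\mathfrak h$ in $\mathcal A$. The partition function satisfies $n^{-2}\log Z_n\to-\mathcal E(\mathfrak h)$. For each $\varepsilon>0$ there is $c>0$ such that, for large $n$,*
$$\mathbb P\Big(\max_{x\in n\Omega}\big|h(x)/n-\mathfrak h(x/n)\big|>\varepsilon\Big)\le e^{-cn^2}.$$

*Proof.* By Proposition 1 and compactness, only uniqueness needs proof.

Suppose that $\Phi_u(z)$ approaches a point of an open edge of $\mathcal N$. Then $z$ approaches one of the points $0$, $u$, $\eta$, $\eta+u$. By (20) and Lemma A1(a), the outward normal derivative of $\sigma_u$ tends to $+\infty$, while the tangential derivative stays bounded. So at a point of an open edge, $\sigma_u$ has derivative $-\infty$ in every inward direction.

Let $r_1,r_2,\dots$ enumerate the rationals, and put $\varphi_1=\sum_j2^{-j}\operatorname{median}(\varphi_-,r_j,\varphi_+)$. Near each point of $\Omega$ some term is constant, so $\nabla\varphi_1$ lies in the interior of $\mathcal N$ almost everywhere in $\Omega$. Moving a minimizer towards $\varphi_1$ shows that its gradient lies in the open edges only on a null set.

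Where the gradients of two minimizers differ, strict convexity forces them, almost everywhere, onto a common edge. The gradient of their average then lies in an open edge. As the average is also a minimizer, the two coincide. ∎

## 5. The limit shape with domain-wall boundary conditions

### 5.1. The inhomogeneous lattice

On $[0,n]^2$, DWBC prescribe $h(i,j)=|i-j|$ along the boundary. In the rescaled coordinates $P=(X,Y)\in[0,1]^2$ we have
$$\varphi_-=|X-Y|,\qquad\varphi_+=\min(X+Y,\,2-X-Y),$$
so this boundary condition is flexible.

Let $I$ and $I'$ be compact intervals with $I'-I\subset(0,\eta)$. Attach $\alpha_i\in I$ to the columns and $\beta_j\in I'$ to the rows, and give the plaquette $(i,j)$ the parameter $\beta_j-\alpha_i$. Assume that $\alpha_{\lfloor nX\rfloor}\to\alpha(X)$ and $\beta_{\lfloor nY\rfloor}\to\beta(Y)$ in $L^1$. On the outer circle define
$$a_X(x)=\int_0^X\epsilon\big(x-\alpha(X')\big)dX',\qquad b_Y(x)=\int_0^Y\epsilon\big(x-\beta(Y')\big)dY',$$
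$$f_P=a_X+b_Y+\tfrac12(1-a_1)(1-b_1).\tag{23}$$
Let $F_P$ be the extension (12) of $f_P$, and let $G_P$ be its conjugate.

The function $f_P$ is nonincreasing on $I$ and $I+\eta$, and nondecreasing on $I'$ and $I'+\eta$. On the four gaps that follow $I$, $I'$, $I+\eta$, $I'+\eta$ it takes the values
$$X-Y,\qquad X+Y,\qquad Y-X,\qquad2-X-Y.\tag{24}$$
Fix a point $x_0$ in the gap between $I'$ and $I+\eta$.

**Theorem 3.** *The limit shape of the inhomogeneous elliptic SOS model with DWBC is*
$$\mathfrak h(P)=\sup_\gamma\,\min_{z\in\gamma}F_P(z),\tag{25}$$
*where $\gamma$ runs over the paths from $x_0$ to $x_0+\eta$ that lie in $0<\operatorname{Im}z\le T/2$ apart from their endpoints.*

*Proof.* Define $\mathfrak h$ by (25). Since $|m|\le1$, it is $1$-Lipschitz in each variable. We must show that it belongs to $\mathcal A$ and minimizes $\mathcal E$.

Assume first that $\alpha$ and $\beta$ take finitely many values, each on a set of positive measure in every neighbourhood of $0$ and of $1$. For $P$ in the open square, $f_P$ is then a step function whose jumps occur at fixed points and never vanish.

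Let $z_1,z_2$ be the two free zeros of Lemma A3. That lemma provides a path joining the low arcs, which every $\gamma$ must meet, and a path joining the high arcs. It follows that
$$\mathfrak h(P)=F_P(z_1)=F_P(z_2),$$
and by (24) that $\varphi_-\le\mathfrak h\le\varphi_+$. So $\mathfrak h\in\mathcal A$. Put
$$\mathfrak g(P)=\tfrac12\big(G_P(z_1)+G_P(z_2)\big).$$

Each of $2\mathfrak h$ and $2\mathfrak g$ is a sum over all zeros minus a sum over the forced zeros. Lemma A2 differentiates the full sums. A forced zero contributes a boundary value of $F_P$ or an extreme value of $G_P$. These are locally Lipschitz in $P$, and almost everywhere they can be differentiated with the extremal point held fixed. Therefore $\mathfrak g$ is locally Lipschitz, and almost everywhere
$$\nabla\mathfrak h=\frac12\sum_{j=1}^2\big(m(z_j-\alpha),m(z_j-\beta)\big),\qquad\nabla\mathfrak g=\frac12\sum_{j=1}^2\big(\nu(z_j-\alpha),\nu(z_j-\beta)\big),\tag{26}$$
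where $\alpha=\alpha(X)$ and $\beta=\beta(Y)$.

The points $z_1,z_2$ are conjugate, or lie on the same outer arc, or both lie on the inner circle. In each case the two terms of $\nabla\mathfrak h$ coincide. Subdifferentials are convex and have a closed graph, so Theorem 1 gives
$$w:=(\mathfrak g_Y,-\mathfrak g_X)\in\partial\sigma_{\beta-\alpha}(\nabla\mathfrak h)\quad\text{almost everywhere.}$$
The field $w$ is locally bounded and divergence-free.

For $\varphi\in\mathcal A$, let $\varphi_\varepsilon=\operatorname{median}(\varphi-\varepsilon,\mathfrak h,\varphi+\varepsilon)$. The difference $\varphi_\varepsilon-\mathfrak h$ has compact support in the open square, so
$$\mathcal E(\varphi_\varepsilon)\ge\mathcal E(\mathfrak h)+\int w\cdot\nabla(\varphi_\varepsilon-\mathfrak h)=\mathcal E(\mathfrak h).$$
As $\varepsilon\to0$, $\nabla\varphi_\varepsilon\to\nabla\varphi$ almost everywhere. Hence $\mathcal E(\varphi)\ge\mathcal E(\mathfrak h)$.

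Now let $\alpha$ and $\beta$ be arbitrary. Partition $I$ into finitely many points and open intervals, such that each interval has length at most $\varepsilon$ and its preimage under $\alpha$ has measure at most $\varepsilon$. Replace the values of $\alpha$ in each interval by its midpoint. Then alter $\alpha$ on a set of measure $\varepsilon$ so that the assumption above holds, and treat $\beta$ in the same way.

This changes $f_P$ by $O(\varepsilon)$ uniformly. By the maximum principle it changes $F_P$, and hence (25), by $O(\varepsilon)$. It also changes $\mathcal E$ by $O(\varepsilon)$ uniformly on $\mathcal A$. Lower semicontinuity of $\mathcal E$ completes the proof. ∎

### 5.2. The homogeneous lattice and the facet

**Corollary 1.** *Let $\alpha=0$ and $\beta=u$. Then $\mathfrak h$ is $C^1$ in the open square, which splits into three parts.*

*(i) The liquid region is the bijective image of $\mathbb A$ under the map sending $z$ to the solution $P$ of the linear system $\nabla F_P(z)=0$. There $\mathfrak h(P)=F_P(z)$ and $\nabla\mathfrak h(P)=\Phi_u(z)$.*

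*(ii) The facet is the set of $P$ for which the elliptic function*
$$Y\zeta(x-u)+(1-Y)\zeta(x-u-\eta)-X\zeta(x-\eta)-(1-X)\zeta(x)\tag{27}$$
*has four real zeros modulo $2\eta$, counted with multiplicity. There $\mathfrak h=1-u/\eta$. The facet is a neighbourhood of the centre, and its boundary lies on an algebraic curve that depends only on $u/\eta$ and $T/\eta$.*

*(iii) At the remaining points, $\mathfrak h$ equals one of the four frozen planes (24).*

*Proof.* The jumps of $f_P$ at $0,u,\eta,\eta+u$ are $-2(1-X)$, $2Y$, $-2X$, $2(1-Y)$, and its mean is $1-u/\eta$. The three parts correspond to the three possible positions of $z_1,z_2$. Lemma A2 shows that $\mathfrak h$ is $C^1$.

For $z\in\mathbb A$, the system $\nabla F_P(z)=0$ has a unique solution $P\in\mathbb R^2$ by Proposition 2. For this $P$, the points $z$, $\bar z$ and two points of the inner circle exhaust the zeros allowed by Lemma A1. So the four jumps are nonzero and alternate in sign, which means $P\in(0,1)^2$. No other point of $\mathbb A$ gives the same $P$. This proves (i).

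By (13), the function (27) is proportional to $\partial_yF_P$ on the inner circle. At the centre of the square, $f_P$ has period $\eta$, so (27) has four simple real zeros, and these persist nearby. On the boundary of the facet, (27) has a multiple zero. Since (27) is an elliptic function depending linearly on $P$, this is an algebraic condition. ∎

**Remark 1.** The kernel $K$ enters (13) only through a constant factor. The facet therefore has the shape it would have for constant conductivity, the free-fermion case $\eta=1/2$.

## 6. Three-colourings and the trigonometric limit

Reducing heights modulo $3$ turns height functions into proper three-colourings. Give a colouring the weight $\prod_xt_{h(x)\bmod3}$, with fugacities $t_0,t_1,t_2>0$.

**Corollary 2.** *If $t_0,t_1,t_2$ are not all equal, there are $T>0$ and $\lambda\in\mathbb R$ such that $t_j$ is proportional to $\vartheta(\lambda+2j/3)^{-3}$. Up to an additive constant, the surface tension of the colouring model is given by Theorem 1 with $\eta=2/3$ and $u=1/3$. Its domain-wall limit shape is given by Corollary 1, and has a flat facet at height $1/2$.*

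*Proof.* For these values of $\eta$ and $u$, the three cases of (1) combine, as in [7], into
$$W=\theta(\tfrac13)\,\vartheta_0\vartheta_1\vartheta_2\,(\vartheta_a\vartheta_c)^{-1}(\vartheta_b\vartheta_{b'})^{-1/2}.$$
So an interior vertex of height $d$ receives the factor $\vartheta_d^{-3}$.

The ratios $\vartheta_0:\vartheta_1:\vartheta_2$ are determined by the complex number
$$\sum_{j=0}^2e^{-2\pi ij/3}\log\vartheta(\lambda+j/3)=-3\sum_{k\equiv1\ (\mathrm{mod}\ 3)}\frac{e^{2\pi ik\lambda}}{2k\sinh\pi kT}.$$
The $k$-th term is at most $k^{-2}$ times the term $k=1$ in modulus, so the latter dominates. As $\lambda$ runs over a period, this number therefore winds once around $0$. The curve shrinks to $0$ as $T\to\infty$ and recedes to infinity as $T\to0$. Hence every nonzero value is attained. ∎

**Remark 2.** As $T\to\infty$, the weights (1) converge uniformly to those of the six-vertex model with $\Delta=-\cos\pi\eta$, so the surface tensions converge uniformly as well. By (21), the set $\partial\sigma_u(0)$, which measures the free energy of a step, shrinks at the rate $e^{-\pi T/2\eta}$.

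## Appendix. Critical points of $\kappa$-harmonic functions

Let $f$ be a step function on the outer circle with $k>0$ jumps. The *arcs* are the intervals between consecutive jumps. Let $F$ be the extension of $f$ and $G$ its conjugate.

The function $DF=F_y+iF_x$ is real on both circles. We extend it to the torus $\mathbb C/(2\eta\mathbb Z+\tau\mathbb Z)$ by $DF(\bar z)=\overline{DF(z)}$, and we extend $F$ and $G$ evenly in $y$.

**Lemma A1.** *(a) Near a jump $J$ at $x_*$, we have $DF=-\dfrac{J+o(1)}{\pi(z-x_*)}$.*

*(b) Near each zero $z_*$, we have $DF\sim c(z-z_*)^d$ with $c\ne0$ and $d\ge1$. There are $k$ zeros on the torus, counted with multiplicity.*

*(c) The inner circle carries an even, nonzero number of zeros. An arc carries an odd number if the jumps at its ends have the same sign, and an even number otherwise.*

*Proof.* By elliptic estimates, the functions $F(x_*+\varepsilon z)$ converge as $\varepsilon\to0$, in $C^1$ away from $0$, to the bounded harmonic function $\mathrm{const}-(J/\pi)\arg z$. This gives (a).

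The equation for $F$ implies $|\bar\partial DF|\le C|DF|$ on the torus away from the jumps. By the similarity principle [26], $DF$ is locally a holomorphic function times a nonvanishing continuous function. This gives the local form in (b). The indices of all zeros and singularities on a torus sum to zero, and each jump has index $-1$, which gives the count.

On the inner circle $DF$ has mean zero. Its signs near the ends of an arc are given by (a). Counting sign changes proves (c). ∎

**Lemma A2.** *Let the values of $f$ vary, with the jumps fixed in position and nonzero. Then the sums $\sum_jF(z_j)$ and $\sum_jG(z_j)$ over all zeros are $C^1$ functions of $f$. Their differentials are $\sum_j\delta F(z_j)$ and $\sum_j\delta G(z_j)$.*

*Proof.* The zeros have positive indices, so they move continuously. Let $z'$ be a zero for $f+\delta f$ close to the zero $z_j$ for $f$. Then $DF(z')=O(|\delta f|)$. By Lemma A1(b), the same bound holds on the segment from $z_j$ to $z'$. Therefore $F(z')-F(z_j)$ and $G(z')-G(z_j)$ are $O(|z'-z_j|\,|\delta f|)=o(|\delta f|)$. ∎

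Suppose now that $f$ has exactly two arcs of local maxima, the *high* arcs, and two arcs of local minima, the *low* arcs. On each of the other $k-4$ arcs, $G$ tends to the same infinity at both ends, so it has a global extremum. Choose one such point on each of these arcs, together with a maximum point and a minimum point of $G$ on the inner circle.

Since $G_x=\kappa F_y$, these $k-2$ points are zeros of $DF$. We call them *forced*, and we call the two remaining zeros $z_1,z_2$ *free*.

**Lemma A3.** *The free zeros are conjugate, or lie on the same arc, or both lie on the inner circle. Put $t=F(z_1)=F(z_2)$. In the closed annulus, the high arcs are joined by a path on which $F\ge t$, and the low arcs by a path on which $F\le t$.*

*Proof.* The first assertion follows from Lemma A1(c).

We claim that every component $U$ of $\{F>t\}$ in $\mathbb A$ adjoins a high arc on which $f>t$. Suppose that $U$ adjoins no arc with $f>t$. By the maximum principle, $U$ then adjoins the inner circle and $F$ attains its maximum over $\overline U$ there. So $DF$ has constant sign on that circle, which is impossible. Thus $U$ adjoins an arc with $f>t$. By Lemma A1(a) it also adjoins any neighbouring arc with a larger value, and the claim follows. Likewise, every component of $\{F<t\}$ adjoins a low arc on which $f<t$.

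View $\mathbb A$ as a disc with a hole. Let $C$ be the free zero in $\mathbb A$, or the inner circle, or the arc containing the free zeros, according to the case. Suppose first that $C$ is neither a high arc nor a low arc. By Lemma A1(b), four sectors meet $C$, and $F-t$ has alternating signs in them.

If the two positive sectors belonged to one component of $\{F>t\}$, a closed curve through $C$ would cut off a negative sector from the low arcs. This contradicts the claim. So the positive sectors lead to different high arcs. In the same way the negative sectors lead to different low arcs. Joining them through $C$ gives the two paths.

If $C$ is a low arc, the signs of the sectors along it are $+,-,+$. As before, the positive sectors lead to different high arcs. The negative sector leads to the other low arc. The case of a high arc is symmetric. ∎
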